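\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage{amsmath}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\cl}[1]{\mathcal{#1}}
\newcommand{\bb}[1]{\mathbb{#1}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\rt}{{\rm t}}
\newcommand{\rloc}{{\rm loc}}
\newcommand{\rqq}{{\rm q}}
\newcommand{\rqa}{{\rm qa}}
\newcommand{\rqc}{{\rm qc}}
\newcommand{\rtr}{{\rm tr}}
\newcommand{\rf}{{\rm f}}
\newcommand{\half}{\tfrac12}
\newcommand{\av}[1]{\big\langle #1\big\rangle}

\begin{document}

\title[Gaps between quantum chromatic numbers]{Unbounded gaps between quantum chromatic numbers}
\author{Claude}
\date{Autonomous unpublished manuscript}

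\keywords{quantum chromatic number, tracial rank, synchronous game, undecidability}
\subjclass[2020]{Primary 05C15, 46L10; Secondary 81P45, 03D35}

\begin{abstract}
We prove that no algorithm estimates the quantum chromatic number or the
commuting quantum chromatic number of a graph, however large an error is
allowed: for every $K$, graphs for which the parameter is at most $3$ cannot be
distinguished from graphs for which it is at least $K$. The same holds for the
projective rank and the tracial rank, with $2+\epsilon$ in place of $3$.
We show that there are graphs with commuting quantum chromatic number $3$ and
arbitrarily large quantum chromatic number, and that the existence of a quantum
homomorphism into a fixed non-bipartite graph is always undecidable.
These results come from a single construction, which turns a synchronous game
into a graph and is valid in the classical, quantum, approximate and commuting
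models at once.
\end{abstract}

\maketitle

\section{Introduction}

Graphs are finite and, unless we say otherwise, have no loops. We use basic facts
about finite von Neumann algebras freely, and follow \cite{psstw} for the notation
concerning quantum correlations.

The quantum chromatic number $\chi_{\rqq}(G)$ of a graph $G$ was studied in
\cite{cmnsw}, and its approximate and commuting versions were defined in \cite{pt}.
These parameters satisfy
\[
\chi_{\rqc}(G)\le\chi_{\rqa}(G)\le\chi_{\rqq}(G)\le\chi(G).
\]
Paulsen, Severini, Stahlke, Todorov and Winter \cite{psstw} constructed a hierarchy
of semidefinite programs whose values $\chi^N_{\rqc}(G)$ increase to
$\chi_{\rqc}(G)$. They proved that one level $N_n$ is exact for all graphs on at most
$n$ vertices, but their argument gives no bound on $N_n$. They also introduced the
tracial rank $\xi_{\rtr}(G)$, a lower bound for $\chi_{\rqc}(G)$ modelled on the
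projective rank $\xi_{\rf}(G)$ of Man\v{c}inska and Roberson \cite{mr}.

It is now known that exact computation is impossible. Building on \cite{ji}, Harris
\cite{harris} encoded every synchronous game as a $3$-colouring game. Together with
\cite{slofstra,mipre}, this makes $3$-colourability undecidable in each quantum
model, and gives graphs that are $3$-colourable in one model and not in the next.
Culf and Mastel \cite{cm} proved a version in which the winning probability is
bounded away from $1$. Undecidability was recently extended to $c$-colouring for
every $c\ge3$ \cite{culf,kn}, and to homomorphisms into certain other graphs
\cite{chjkm}. All these results compare $c$ colours with $c+1$. They leave open
whether the quantum chromatic numbers can be \emph{estimated}, and whether they can
be far from one another.

Much larger gaps are known when the lower bound is classical. Completing a programme
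of Ciardo \cite{ciardo}, Ciardo and Mottet \cite{cimo} constructed graphs with
$\chi_{\rqq}(G)=3$ and $\chi(G)$ arbitrarily large, and it is shown in \cite{oai} to
be NP-hard to distinguish $3$-colourable graphs from graphs without large independent
sets. Neither result gives a lower bound for a quantum parameter.

In the present paper we obtain such lower bounds. Given a synchronous game and
integers $m$ and $K$, we construct a graph $G$ with the following two properties, in
each of the four models. If the game can be won with certainty, then $G$ has a
homomorphism to the cycle $C_{2m+1}$ in that model. If it cannot be won with
probability close to $1$, then the rank of $G$ in that model is at least $K$
(Theorem~\ref{th_main}). With the theorems ${\rm MIP}^*={\rm RE}$ \cite{mipre} and
${\rm MIP}^{\rm co}={\rm coRE}$ \cite{lin}, it follows that no algorithm
distinguishes
\[
\chi_{\rt}(G)\le3\quad\text{from}\quad\chi_{\rt}(G)\ge K,
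\qquad \rt\in\{\rqq,\rqa,\rqc\},
\]
for any $K>3$. In particular, a computable choice of level in the hierarchy of
\cite{psstw} always returns at most $3$ on some graphs with $\chi_{\rqc}(G)\geq K$.
We also obtain graphs with
\[
\chi_{\rqc}(G)=3,\quad \xi_{\rtr}(G)\le 2+\tfrac1m,\quad
\chi_{\rqa}(G)\ge K,\quad \xi_{\rf}(G)\ge K,
\]
we strengthen the theorem of \cite{cimo} from $\chi$ to the fractional chromatic
number, and we prove the quantum and commuting analogues of the
Hell--Ne\v{s}et\v{r}il dichotomy \cite{hn}, including the promise form proposed
classically in \cite{bg}. The number $3$ cannot be lowered. The one comparison that
we do not settle is whether $\chi_{\rqq}$ is bounded by a function of $\chi_{\rqa}$;
see Remark~\ref{r_open}.

The vertices of our graph are decision trees, which measure independent copies of a
strategy and return a point of the circle. From a tracial representation of the graph
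we build an operator-valued Lipschitz function of the tree. Its partial derivatives
commute at almost every point, and we use this to recover a strategy from a suitable
level of a random tree.

Several of the ingredients have earlier sources. Measuring one copy of a strategy in
each register is the method of \cite{ciardo,cimo}. Joins of the projections in a
tracial representation are used in \cite[Theorem~6.12]{psstw}, and our Lipschitz
function is a supremum in the spectral order of Olson \cite{olson}. As we recall it,
the classical argument of \cite{oai} also uses circle-valued labels, turns an
independent set into a Lipschitz function, and switches summands on gradually. We
claim no originality for these three devices, and use no result of that paper.
Section~\ref{s_proj} adapts the repetition scheme of Feige and Kilian \cite{fk},
studied for entangled players in \cite{kv}, to weighted strategies like those of
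\cite{ds}. The main new work is in Sections~\ref{s_lip} and~\ref{s_lower}.

\section{Synchronous games and tracial algebras}\label{s_prelim}

In this section we fix our conventions and state the main theorem. Throughout,
$\rt\in\{\rloc,\rqq,\rqa,\rqc\}$, and $C_{\rt}$ is the corresponding set of
correlations.

A \emph{tracial algebra} is a von Neumann algebra $\cl M$ with separable predual and
a faithful normal tracial state $\tau$. We write $\|A\|_p=\tau(|A|^p)^{1/p}$. We call
$\cl M$ a \emph{$\rloc$-algebra} if it is abelian, a \emph{$\rqq$-algebra} if it is
finite dimensional, and a \emph{$\rqa$-algebra} if it has a trace preserving embedding
into a tracial ultraproduct of matrix algebras. Every tracial algebra is a
\emph{$\rqc$-algebra}. Each class is closed under tensor products. By
\cite[Corollary~5.6]{psstw} and, for $\rt=\rqa$, by \cite{kps}, the synchronous
correlations in $C_{\rt}$ are exactly those of the form
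\[
p(i,j|v,w)=\tau(E_{v,i}E_{w,j}),
\]
where the $(E_{v,i})_i$ are PVM's in a $\rt$-algebra. Such an entry vanishes if and
only if $E_{v,i}E_{w,j}=0$.

Thus $G\to_{\rt}H$ means that some $\rt$-algebra contains PVM's
$(E_{v,i})_{i\in V(H)}$, $v\in V(G)$, with $E_{v,i}E_{w,j}=0$ whenever $v\sim w$ and
$i\not\sim j$, and $\chi_{\rt}(G)$ is the least $c$ with $G\to_{\rt}K_c$. The rank
$\xi_{\rt}(G)$ is the infimum of the numbers $u$ for which some $\rt$-algebra contains
projections $P_v$ of trace $1/u$ with $P_vP_w=0$ whenever $v\sim w$. By
\cite[Theorems~6.6 and~6.8]{psstw}, $\xi_{\rt}\le\chi_{\rt}$, the rank is monotone
under $\to_{\rt}$, and $\xi_{\rloc}$, $\xi_{\rqq}$, $\xi_{\rqc}$ are respectively the
fractional chromatic number $\chi_{\rf}$, the projective rank $\xi_{\rf}$ and the
tracial rank $\xi_{\rtr}$. Note that $\xi_{\rtr}\le\xi_{\rqa}\le\xi_{\rf}$.

\begin{definition}
A \emph{synchronous game} $\cl G$ consists of finite non-empty sets $I$ and $O$ and a
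set $\cl L\subseteq I^2\times O^2$ of losing quadruples, which contains $(v,v,i,j)$
whenever $i\ne j$. Its \emph{defect} is
\[
\delta_{\rt}(\cl G)=\inf_{p\in C_{\rt}}\sum_{(v,w,i,j)\in\cl L}p(i,j|v,w).
\]
A \emph{perfect $\rt$-strategy} is a correlation $p\in C_{\rt}$ for which this sum is
zero.
\end{definition}

If the value of $\cl G$ for some distribution of questions is at most $1-\epsilon$,
then its defect is at least $\epsilon$.

\begin{theorem}\label{th_main}
There is an algorithm which, given a synchronous game $\cl G$, positive integers $m$
and $K$ and a rational $\epsilon>0$, produces a graph $G$ such that, for every
$\rt\in\{\rloc,\rqq,\rqa,\rqc\}$:
\begin{itemize}
\item[(i)] if $\cl G$ has a perfect $\rt$-strategy, then $G\to_{\rt}C_{2m+1}$, and
hence $\chi_{\rt}(G)\le3$ and $\xi_{\rt}(G)\le2+\frac1m$;
\item[(ii)] if $\delta_{\rt}(\cl G)\ge\epsilon$, then
$\chi_{\rt}(G)\ge\xi_{\rt}(G)\ge K$.
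\end{itemize}
\end{theorem}

The proof is completed at the end of Section~\ref{s_lower}. We write $\pm A\le B$ for
$-B\le A\le B$. In that case $A=B^{1/2}VB^{1/2}$ for a selfadjoint contraction $V$,
so that
\begin{equation}\label{eq_dom}
\|A\|_1\le\tau(B)\qquad\text{and}\qquad A^2\le\|B\|\,B.
\end{equation}
We shall also need two standard facts.

\begin{lemma}\label{l_standard}
Let $\cl M$ be a $\rt$-algebra.
\begin{itemize}
\item[(i)] If $D\in\cl M$ is positive, $\|D\|_2=1$, and the $(E_{v,i})_i$ are POVM's
in $\cl M$, then $p(i,j|v,w)=\tau(E_{v,i}DE_{w,j}D)$ belongs to $C_{\rt}$.
\item[(ii)] If $A,B\in\cl M$ are positive, then
$\|A^{1/2}-B^{1/2}\|_4^2\le\|A-B\|_2$.
\end{itemize}
\end{lemma}
\begin{proof}
(i) Let the two players act on $L^2(\cl M)$ by left and right multiplication, with
state $D$. This settles the case $\rqc$. If $\cl M$ is abelian, all the operators
commute. If $\cl M$ is finite dimensional, $L^2(\cl M)$ is a direct sum of spaces
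$\bb C^d\otimes\bb C^d$ with the players acting on different legs. In the case
$\rqa$, lift $D$ and the POVM's to matrices and take the limit.

(ii) Let $H=A^{1/2}-B^{1/2}$ and $S=A^{1/2}+B^{1/2}$. Then $\pm H\le S$ and
$2(A-B)=SH+HS$, so
$\tau(H^4)\le\tau(S|H|^3)=\tau((A-B)H|H|)\le\|A-B\|_2\|H\|_4^2$.
\end{proof}

\section{Projection games}\label{s_proj}

In this section we replace a synchronous game by a game for which even a very weak
strategy is informative.

A \emph{projection game} $\cl P$ has disjoint finite sets $\cl X$ and $\cl Y$ of
questions, a finite non-empty answer set $A_q$ for each question $q$, and a finite set
of \emph{edges} with a probability distribution of full support. An edge $e$ has
endpoints $x\in\cl X$ and $y\in\cl Y$ and carries a map $\pi_e:A_x\to A_y$. Every
question lies on an edge, and multiple edges are allowed. Whenever an edge $e$ is
under discussion, $x$ and $y$ denote its endpoints.

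\begin{definition}
A \emph{perfect $\rt$-strategy} for $\cl P$ is a family of PVM's
$(E_{q,a})_{a\in A_q}$ in a $\rt$-algebra such that
$E_{y,a}=\sum_{\pi_e(b)=a}E_{x,b}$ for all $e$ and $a$.
A \emph{weak $\rt$-strategy of quality $\gamma$} is a family of positive operators
$M_{q,a}$ in a $\rt$-algebra, not all zero, such that $\sum_aM_{q,a}\le1$ for every
$q$ and
\begin{equation}\label{eq_weak}
\E_e\sum_b\tau(M_{x,b}M_{y,\pi_e(b)})\ \ge\
\gamma\,\E_e\Big(\sum_b\tau(M_{x,b})+\sum_a\tau(M_{y,a})\Big).
\end{equation}
\end{definition}

\begin{prop}\label{p_rep}
From a synchronous game $\cl G$ and rationals $\epsilon,\gamma>0$ one can compute a
projection game $\cl P$ such that, for every $\rt$:
\begin{itemize}
\item[(i)] if $\cl G$ has a perfect $\rt$-strategy, then so does $\cl P$;
\item[(ii)] if $\cl P$ has a weak $\rt$-strategy of quality $\gamma$, then
$\delta_{\rt}(\cl G)<\epsilon$.
\end{itemize}
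\end{prop}
\begin{proof}
A \emph{variable} is a pair $\beta\in I\times O$. A \emph{constraint} $C$ is either a
question $v\in I$, with outcome set $O$, or a quadruple $l=(v,w,i,j)\in\cl L$, with
outcome set $\{0,1,2\}$. An \emph{incidence} is a triple $\iota=(C,\beta,\varphi)$ of
one of the forms
\[
(v,(v,i),1_{\{i\}}),\qquad (l,(v,i),1_{\{1\}}),\qquad (l,(w,j),1_{\{2\}}),
\]
where $\varphi$ is a $\{0,1\}$-valued function on the outcomes of $C$. Let $\cl J$ be
the set of incidences. Choose $n$ so large that
$\eta:=(3|\cl J|/n\gamma^2)^{1/2}$ satisfies $\eta\le1$ and
$16\eta^{1/2}|\cl L|<\epsilon$.

Consider $n$ coordinates, each with an independent, uniformly random incidence
$\iota=(C,\beta,\varphi)$. The \emph{mode} of a coordinate determines what is
revealed about $\iota$, and what is recorded about an outcome $b$ of $C$:
\[
\begin{array}{c|ccccc}
\text{mode}&0&1&2&3&4\\\hline
\text{revealed}&\text{nothing}&\iota&\iota&\beta&\iota\\
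\text{recorded}&\text{nothing}&\text{nothing}&b&\varphi(b)&\varphi(b)
\end{array}
\]
To choose an edge of $\cl P$, choose the incidences, and give the coordinates
independent uniform modes in $\{0,2,3\}$. The question $x$ is the list of the $n$
constraints, and an answer to it is a list of outcomes. The question $y$ consists of
the modes and the revealed data, and $\pi_e$ sends a list of outcomes to its record.

(i) Let $(E_{v,i})$ be PVM's in $\cl M$ giving a perfect strategy. Associate with the
constraint $v$ the PVM $(E_{v,i})_i$, with $l$ the PVM
$(1-E_{v,i}-E_{w,j},E_{v,i},E_{w,j})$, and with the variable $(v,i)$ the PVM
$(1-E_{v,i},E_{v,i})$. Their tensor products in $\cl M^{\otimes n}$ form a perfect
strategy for $\cl P$.

(ii) Let $(M_{q,a})$ satisfy \eqref{eq_weak}, and let $\alpha$ and $\alpha'$ be the
expectations of the two sums on its right. Both are positive. Given any list of modes
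and any record, add the $M_{x,b}$ over the answers $b$ with that record, and take the
conditional expectation given the revealed data. Let $N$ be the expected sum, over all
records, of the squared $2$-norms of these operators. Thus $N$ is a function of the
modes, with values in $[0,\alpha]$.

Fix a coordinate. Call a choice of modes, revealed data and records for all the other
coordinates a \emph{cell}. In a given cell, write $D$, $D_{C,b}$ and $D_{\beta,a}$ for
the operators obtained when the fixed coordinate has mode $0$, $2$ and $3$
respectively, and put $D_C=\sum_bD_{C,b}$. The changes of mode $0\to1$, $2\to1$ and
$3\to4$ increase the contribution of the cell to $N$ by
\begin{equation}\label{eq_three}
\begin{gathered}
\E_\iota\|D_C-D\|_2^2,\qquad
\E_\iota\sum_{b\ne b'}\tau(D_{C,b}D_{C,b'}),\\
\E_\iota\sum_a\Big\|\sum_{\varphi(b)=a}D_{C,b}-D_{\beta,a}\Big\|_2^2,
\end{gathered}
\end{equation}
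respectively. The change $4\to1$ merges records and so does not decrease $N$ either.
Hence $N$ is largest when the coordinate has mode $1$.

Now choose the modes as in $\cl P$, and independently in each coordinate apply the
relevant one of the three changes with probability $s$. Let $N(s)$ be the expected
value of $N$. It is non-decreasing in $s$. By \eqref{eq_weak} and the Cauchy--Schwarz
inequality, $(N(0)\alpha')^{1/2}\ge\gamma(\alpha+\alpha')$, so
$N(0)\ge4\gamma^2\alpha$. The derivative $N'(s)$ is one third of the sum, over the
coordinates, of the three expected increases. So for some $s$ and some coordinate
these three increases have sum at most $3\alpha/n$. If that coordinate is put in mode
$0$, the expected value of $N$ is still at least
$N(s)-3\alpha/n\ge\gamma^2\alpha$. Consequently there is a cell in which $D\ne0$ and
the quantities \eqref{eq_three} have sum at most $3\|D\|_2^2/n\gamma^2$.

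Rescale so that $\|D\|_2=1$. For every single incidence, each expression averaged in
\eqref{eq_three} is then at most $\eta^2$. Choose POVM's $(E_{v,i})_i$ in $\cl M$ with
$D_{v,i}=D_v^{1/2}E_{v,i}D_v^{1/2}$, and put $S_{v,i}=D^{1/2}E_{v,i}D^{1/2}$. By
Lemma~\ref{l_standard}(ii) and H\"older's inequality,
$\|S_{v,i}-D_{v,i}\|_2\le3\eta^{1/2}$. If $l=(v,w,i,j)\in\cl L$, then $D_{v,i}$ and
$D_{l,1}$ are both within $\eta$ of $D_{\beta,1}$, where $\beta=(v,i)$. Thus
$\|S_{v,i}-D_{l,1}\|_2\le5\eta^{1/2}$, and likewise
$\|S_{w,j}-D_{l,2}\|_2\le5\eta^{1/2}$. As $\|S_{w,j}\|_2\le1$ and
$\|D_{l,1}\|_2\le2$,
\[
\tau(E_{v,i}DE_{w,j}D)=\tau(S_{v,i}S_{w,j})\le\tau(D_{l,1}D_{l,2})+15\eta^{1/2}
\le16\eta^{1/2}.
\]
Lemma~\ref{l_standard}(i) now gives $\delta_{\rt}(\cl G)<\epsilon$.
\end{proof}

\section{The graph of a projection game}\label{s_graph}

In this section we define the graph, and map it to an odd cycle when the game has a
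perfect strategy. Fix a projection game $\cl P$, and let $\bb T=\bb R/\bb Z$ with its
usual metric.

A \emph{program} on $n$ registers is a finite rooted tree of the following kind. Each
inner node names a register and a question $x\in\cl X$, and has one child for each
answer in $A_x$. No register is named twice on a branch. Each terminal node, called an
\emph{exit}, carries a value in $\bb T$. Only finitely many underlying trees are
possible. We write $p+\half$ for the program obtained from $p$ by adding $\half$ to
every value.

A \emph{pattern} is a family of non-empty sets $\sigma_q\subseteq A_q$,
$q\in\cl X\cup\cl Y$, such that $\pi_e(\sigma_x)=\sigma_y$ for every edge $e$. Suppose
that a pattern is given for each register, and denote this list by $\sigma$. An exit
is \emph{reachable} if every answer on its branch belongs to the pattern of the
register concerned. Let $p(\sigma)\subseteq\bb T$ be the non-empty set of values at the
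reachable exits, and set
\[
d(p,q)=\max_\sigma d_{\rm H}\big(p(\sigma),q(\sigma)\big),
\]
where $d_{\rm H}$ is the Hausdorff distance. If there are no patterns, set $d=0$. Then
$d$ is a pseudometric, invariant under $p\mapsto p+\half$. For two programs with the
same underlying tree, it is at most the largest distance between corresponding values.

\begin{definition}
Let $m,r\in\bb N$ and $L=16m$. The vertices of $G(\cl P,m,r)$ are the programs on
$2^r-1$ registers with values in $L^{-1}\bb Z/\bb Z$. Vertices $v$ and $w$ are
adjacent if $d(v,w+\half)\le2/L$.
\end{definition}

This graph is finite and computable from $\cl P$, $m$ and $r$. It may have loops.

\begin{prop}\label{p_complete}
If $\cl P$ has a perfect $\rt$-strategy, then $G(\cl P,m,r)$ has no loops and
$G(\cl P,m,r)\to_{\rt}C_{2m+1}$.
\end{prop}
\begin{proof}
Let the strategy lie in $\cl M\subseteq\cl B(\cl H)$, and let $n=2^r-1$. For an exit
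$f$ of a program, let $E_f\in\cl M^{\otimes n}$ be the tensor product of the
projections $E_{x,b}$ named on its branch, with $1$ in the unused registers. The exits
of each program form a PVM.

Every non-zero $\psi\in\cl H$ defines a pattern $\sigma_q=\{a:E_{q,a}\psi\ne0\}$. So a
non-zero product vector $\psi\in\cl H^{\otimes n}$ defines a list $\sigma$ of patterns,
and $f$ is reachable exactly when $E_f\psi\ne0$. Let $v\sim w$, and let $f$ and $f'$ be
exits of $v$ and $w$, with values $\theta$ and $\theta'$. The range of $E_f$ is spanned
by product vectors $\psi$, and for each of them $v(\sigma)=\{\theta\}$. Therefore
$E_{f'}E_f=0$ unless $\theta'$ is within $2/L=1/8m$ of $\theta+\half$.

Give $\theta\in[0,1)$ the colour $\lfloor(2m+1)\theta\rfloor\in\bb Z_{2m+1}$, and add
up the projections $E_f$ of each colour. If $\theta'$ is within $1/8m$ of
$\theta+\half$, the two colours differ by $\pm m$, and these differences define a cycle
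of length $2m+1$. A loop at $v$ would force $E_f=0$ for every exit $f$ of $v$, which is
impossible.
\end{proof}

\section{Lipschitz functions from tracial representations}\label{s_lip}

Throughout this section and the next, $G=G(\cl P,m,r)$, and $P_v$, $v\in V(G)$, are
projections in a $\rt$-algebra $\cl M$ with
\begin{equation}\label{eq_rep}
\tau(P_v)\ge1/K,\qquad P_vP_w=0\ \text{ whenever }v\sim w.
\end{equation}
We extend them to a function on all programs, and study its derivatives along a family
of random programs.

For $h\in[0,\infty)^{V(G)}$, let
\[
\Phi(h)=\int_0^\infty\bigvee\{P_v:h_v>\theta\}\,d\theta .
\]
If $h\le h'+\eta$ with $\eta\ge0$, then $\Phi(h)\le\Phi(h')+\eta$. Hence
$\|\Phi(h)-\Phi(h')\|\le\|h-h'\|_\infty$. For a program $p$ on $2^r-1$ registers, put
\[
h_v(p)=\max\{0,1-L\,d(p,v)\},\qquad F(p)=\Phi(h(p)).
\]
Then $0\le F\le1$, and $F$ takes values in a finite dimensional subspace of $\cl M$.
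Some vertex $v$ is within $1/2L$ of $p$, and then $F(p)\ge\half P_v$. If $h_v(p)>0$ and
$h_w(p+\half)>0$, then $v\sim w$. Thus
\begin{equation}\label{eq_odd}
\tau(F(p)^2)\ge\frac1{4K},\qquad F(p)F(p+\half)=0.
\end{equation}

Fix an integer $J\ge4$. Let $\phi(s)=\min\{\max\{s,0\},1\}$, and let
$\{\theta\}\in[0,1)$ denote the representative of $\theta\in\bb T$.

\begin{definition}
A \emph{configuration} of height $0$ is a point $z\in\bb T$; its program asks nothing
and returns $z$. A configuration of height $j\ge1$ is a tuple
\[
\omega=\big(e,\,i,\,s,\,(\omega^1_a)_{a\in A_y},\,(\omega^2_b)_{b\in A_x}\big),
\]
where $e$ is an edge, $i\in\{1,2\}$, $s\in[-1,J-1]$, and the $\omega^1_a$ and
$\omega^2_b$ are configurations of height $j-1$. Its program $p(\omega)$ uses $2^j-1$
registers. It asks $x$ on the first one. On receiving the answer $b$, it runs
$p(\omega^1_{\pi_e(b)})$ on the next $2^{j-1}-1$ registers, and $p(\omega^2_b)$ on the
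remaining ones. If these return $\theta_1$ and $\theta_2$, it returns
\[
\theta_i+\phi(s)\{\theta_{3-i}\}.
\]
\end{definition}

In a \emph{random} configuration all the components are independent, $e$ has the given
distribution, and $i$, $s$ and $z$ are uniform.

We call the $\omega^i_c$ the \emph{children} of $\omega$, and say that the
$\omega^{3-i}_c$ are \emph{frozen}. Passing repeatedly to children, we associate with a
configuration of height $r$ a rooted tree of height $r$. From now on the words node,
leaf and branch refer to this tree. Each inner node $u$ has a \emph{parameter} $s_u$,
and each leaf $\lambda$ has a parameter $z_\lambda$. All the other data, including the
frozen configurations in their entirety, form the \emph{skeleton}. The skeleton
determines the tree, and given the skeleton the parameters are independent and uniform.

At an inner node with edge $e$, we divide the children into \emph{groups} indexed by
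$a\in A_y$. Group $a$ is $\{a\}$ if $i=1$, and $\pi_e^{-1}(a)$ if $i=2$. To \emph{flip}
a configuration is to add $\half$ to the parameters of all its leaves.

\begin{lemma}\label{l_conf}
Let $\omega$ have height $r$, and let $u$ be an inner node.
\begin{itemize}
\item[(i)] If the skeleton is fixed and the parameter of each node $w$ changes by
$t_w$, then $p(\omega)$ moves a distance at most $\max\sum_w|t_w|$, where the sum is
along a branch and the maximum is over branches. Flipping $\omega$ adds $\half$ to
$p(\omega)$.
\item[(ii)] If $s_u\le0$, the sets $p(\omega)(\sigma)$ depend on the configuration at
$u$ only through $i$, the children of $u$, and one question, namely $y$ if $i=1$ and
$x$ if $i=2$.
\item[(iii)] If $s_u\ge1$, then $p(\omega)$ depends neither on $s_u$ nor on the value
of $i$ at $u$. Moreover, flipping $\omega^1_a$ at $u$ has the same effect as flipping
all the $\omega^2_b$ with $\pi_e(b)=a$.
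\end{itemize}
\end{lemma}
\begin{proof}
The skeleton determines the tree underlying $p(\omega)$. By induction, the value at an
exit is $z_\lambda+\sum_w\phi(s_w)f_w$, where $w$ runs over the ancestors of a leaf
$\lambda$, and $\lambda$ and the numbers $f_w\in[0,1)$ depend only on the exit and the
skeleton. This gives (i).

The sets of values of a program built as in the definition depend only on the sets of
values of its components, since these use disjoint registers. So in (ii) we may assume
that $u$ is the root. Write $\sigma$ for the pattern of the first register, and
$\sigma'$, $\sigma''$ for the lists on the two blocks. The set of values is
$\bigcup_{b\in\sigma_x}p(\omega^2_b)(\sigma'')$ if $i=2$. If $i=1$, it is
$\bigcup_{a\in\sigma_y}p(\omega^1_a)(\sigma')$, because $\pi_e(\sigma_x)=\sigma_y$.
In (iii), the program at $u$ returns $\theta_1+\theta_2$.
\end{proof}

We regard $F$ as a function of $\omega$. For a fixed skeleton it is a Lipschitz function
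of the parameters, and $\partial_w$ denotes the derivative in the parameter of the node
$w$. Part (iii) of the next lemma is where the exact orthogonality in \eqref{eq_rep},
through the use of joins, gives more than a bound on a norm.

\begin{lemma}\label{l_flow}
There are positive operator-valued functions $G_w$, indexed by the nodes, such that
almost everywhere:
\begin{itemize}
\item[(i)] $G_{\rm root}\le L$, and $\sum_cG_c\le G_u$, the sum being over the children
of an inner node $u$;
\item[(ii)] $\pm\partial_wF\le G_w$ for every node $w$;
\item[(iii)] for each child $c$ of $u$ one can write $\partial_uF=D+D'$, with
$\pm D\le G_c$ and $\pm D'\le G_u-G_c$.
\end{itemize}
On the set where $s_u<0$, all the $G_w$ depend on the configuration at $u$ only through
the data listed in Lemma~\ref{l_conf}(ii).
\end{lemma}
\begin{proof}
Fix the skeleton. At almost every point, all the Lipschitz functions $h_v(p(\omega))$
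are differentiable, and any two with the same value have the same gradient. At such a
point let $\theta_1>\theta_2>\cdots$ be their distinct values, let
$g_j=(g_{j,w})_w$ be the gradient belonging to $\theta_j$, and put
\[
E_j=\bigvee_{h_v\ge\theta_j}P_v-\bigvee_{h_v>\theta_j}P_v .
\]
These projections are mutually orthogonal, and $F=\sum_j\theta_jE_j$. If each $h_v$ is
replaced by its affine approximation, then near the point the same formula holds with
the same projections $E_j$. (If $\theta_j=0$ then $g_j=0$.) Since $\Phi$ is Lipschitz,
it follows that
\[
\partial_wF=\sum_jg_{j,w}E_j .
\]
By Lemma~\ref{l_conf}(i), $\sum_{w\in\cl A}|g_{j,w}|\le L$ for every set $\cl A$ of
nodes that meets each branch at most once. Define $n_{j,\lambda}=|g_{j,\lambda}|$ at the
leaves and $n_{j,u}=\max\{|g_{j,u}|,\sum_cn_{j,c}\}$ at the inner nodes. Then
$n_{j,{\rm root}}$ is one of the sums just mentioned, so is at most $L$. Take
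\[
G_w=\sum_jn_{j,w}E_j,\qquad D=\sum_j\frac{n_{j,c}}{n_{j,u}}\,g_{j,u}E_j ,
\]
with $0/0=0$. Properties (i)--(iii) are immediate. The last assertion holds because the
$G_w$ are determined by the functions $h_v(p(\omega))$.
\end{proof}

Let $\E_w$ denote the average over the parameters of $w$ and all its descendants, with
everything else fixed. For a leaf $\lambda$, let $T_\lambda=\half({\rm id}+\E_\lambda)$,
and let $T$ be the product of all the $T_\lambda$. On the Fourier expansion in the leaf
parameters, $T$ multiplies the term of frequency $\mathbf n$ by
$2^{-|{\rm supp}\,\mathbf n|}$. Set
\[
\tilde F=TF,\qquad\tilde G_w=TG_w,\qquad\Delta_\lambda=\tilde F-\E_\lambda\tilde F,
\qquad N_w=\sum_{\lambda}\Delta_\lambda^2,
\]
the last sum being over the leaves at or below $w$. Since $T$ is an average of
translations, Lemma~\ref{l_flow} holds for $\tilde F$ and $\tilde G_w$ as well.

Integrating $\partial_\lambda F$ along both arcs between two points of $\bb T$ gives
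\begin{equation}\label{eq_arc}
\pm(F-\E_\lambda F)\le\half\E_\lambda G_\lambda .
\end{equation}
The same is true for $\tilde F$, and $\half\E_\lambda\tilde G_\lambda\le\tilde G_\lambda$
because of the factor $T_\lambda$. Hence
\begin{equation}\label{eq_Delta}
\pm\Delta_\lambda\le\tilde G_\lambda .
\end{equation}
Finally, $j4^{-j}\le1$ for all $j$, so Parseval's identity in the parameters of the
leaves below $w$ gives the operator inequality
\begin{equation}\label{eq_Bessel}
\E_wN_w\le1 .
\end{equation}

We close the section with an estimate saying that a function with small derivatives
lives mostly on a fixed subspace of small trace. The proof is the usual semigroup proof
of a logarithmic Sobolev inequality, with entropy production bounded by a trace norm in
the manner of \cite{aud}.

\begin{lemma}\label{l_entropy}
Let $f$ be a Lipschitz function on a finite product of intervals of length at most $J$,
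with values in the selfadjoint contractions of a finite dimensional subspace of
$\cl M$. Let $V=\E f^2$ and $0<\kappa\le1$. Then
\[
\log(e/\kappa)\,\tau(\min\{V,\kappa\})\le2\,\E\|f\|_1+2J\sum_w\E\|\partial_wf\|_1 .
\]
\end{lemma}
\begin{proof}
Let $\eta(x)=x\log(e/x)$. First let $g$ be a function from $\{0,1\}^n$ to the positive
elements of $\cl M$, and let $g^j$ be $g$ with the $j$th digit of its argument reversed.
We claim that
\begin{equation}\label{eq_ent}
\tau(\eta(\E g))\le\E\tau(\eta(g))+\half\sum_j\E\|g-g^j\|_1 .
\end{equation}
We may assume that $g$ is invertible. Let $g_s$ be the average obtained by resampling
each digit with probability $1-e^{-s}$. Then
\[
\frac{d}{ds}\E\tau(\eta(g_s))
=\frac14\sum_j\E\tau\big((g_s-g_s^j)(\log g_s-\log g_s^j)\big).
\]
We have $\E\|g_s-g_s^j\|_1\le e^{-s}\E\|g-g^j\|_1$. Each of $g_s$ and $g_s^j$ is at most
$\coth(s/2)$ times the other, so $\|\log g_s-\log g_s^j\|\le\log\coth(s/2)$ by operator
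monotonicity of the logarithm. Since
$\int_0^\infty e^{-s}\log\coth(s/2)\,ds=2\log2<2$, integration proves \eqref{eq_ent}.

Now let $g=f^2$, and describe each variable by the binary digits of its relative
position in its interval. Applying \eqref{eq_ent} to the conditional expectations of $g$
on finitely many digits and passing to the limit, we obtain \eqref{eq_ent} for $g$.
Reversing the $b$th digit of the variable $w$ keeps it in a dyadic subinterval of length
at most $2^{1-b}J$. Since $\|g-g^j\|_1\le2\|f-f^j\|_1$, the digits of $w$ contribute at
most $4J\,\E\|\partial_wf\|_1$ to the sum in \eqref{eq_ent}. It remains to note that
$\eta(x^2)\le2x$ and $\log(e/\kappa)\min\{x,\kappa\}\le\eta(x)$ for $x\in[0,1]$.
\end{proof}

\section{A lower bound for the tracial rank}\label{s_lower}

In this section we prove the following theorem. The essential point is that $r$ and
$\gamma$ do not depend on the game.

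\begin{theorem}\label{th_sound}
From $m$ and $K$ one can compute $r\in\bb N$ and a rational $\gamma>0$ with the
following property. If $\cl P$ is a projection game and $G(\cl P,m,r)$ has a
representation \eqref{eq_rep} in a $\rt$-algebra, then $\cl P$ has a weak
$\rt$-strategy of quality $\gamma$.
\end{theorem}

The operator $N_c$ measures how much $F$ depends on the child $c$ of a node $u$, and we
shall treat it as the measurement operator for the answer $c$. When $s_u<0$, these
operators involve only one endpoint of the edge at $u$. When $s_u>1$, the operators for
the two endpoints are tied together by Lemma~\ref{l_conf}(iii). We show that, at a well
chosen depth, they stay comparable as $s_u$ passes from one range to the other.

We choose the constants in the following order:
\[
k=16KL,\quad\mu=\frac{4^{-k}}{32K},\quad\rho_0=\frac{384L}{\mu},\quad
\Gamma=3^{2L(\rho_0+1)},\quad J=\frac{12\Gamma}{\mu},
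\]
then $r$ and a rational $\kappa\in(0,1)$ with
\begin{equation}\label{eq_const}
\frac{56\,\Gamma JL^2}{\sqrt r}\le\frac\mu{48},\qquad
\frac{48\,\Gamma J^2rL}{\log(e/\kappa)}\le\frac\mu{48},
\end{equation}
and finally $\gamma=\kappa^2\mu/8J$.

Let $\omega$ be a random configuration of height $r$, and let $\rho$ be independent of
it and uniform in $[\rho_0,\rho_0+1]$. For each node $w$, set
\[
B_w=\E_w\tilde G_w,\qquad W_w=\E_wN_w,\qquad Z_w=B_w-\rho W_w .
\]
For an inner node $u$, let $P_u$ be the spectral projection of $Z_u$ for $(0,\infty)$,
and let $Q_u=1-P_u$. These do not depend on the parameters at or below $u$. For a
selfadjoint $Z$ and a projection $P$, put
\begin{equation}\label{eq_def}
\varepsilon(Z,P)=\tau(Z_+)-\tau(PZ)=\tau((1-P)Z_+)+\tau(PZ_-)\ge0 .
\end{equation}

\begin{lemma}\label{l_level}
There is a depth $\ell\in\{0,\dots,r-1\}$ such that, summing over the nodes $u$ of depth
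$\ell$ and their children $c$,
\[
\E\sum_{u,c}\tau\big(\tilde G_c(\tilde G_u-\tilde G_c)\big)\le\frac{2L^2}r,\qquad
\E\sum_{u,c}\varepsilon(Z_c,P_u)\le\frac{4L}r .
\]
\end{lemma}
\begin{proof}
Let $a_\ell$, $b_\ell$ and $n_\ell$ be the expected sums, over the nodes $w$ of depth
$\ell$, of $\tau(\tilde G_w^2)$, $\tau((Z_w)_+)$ and $\tau(\tilde G_w)$ respectively.
Then $a_0\le L^2$ and $0\le b_\ell\le n_\ell\le L$. Since
$\sum_c\tilde G_c\le\tilde G_u$, the first expectation in the statement is at most
$a_\ell-a_{\ell+1}$. Since
\[
Z_u=\E_u\Big(\sum_cZ_c+\tilde G_u-\sum_c\tilde G_c\Big)
\]
and $\tau(P_uZ_u)=\tau((Z_u)_+)$, the second is at most
$b_{\ell+1}-b_\ell+n_\ell-n_{\ell+1}$. Both expectations are non-negative, and their sums
over $\ell$ are at most $L^2$ and $2L$. Divide them by these bounds, and choose $\ell$ to
minimise the sum of the two quotients.
\end{proof}

Fix this $\ell$. For a quantity $f$ attached to a node $u$ of depth $\ell$, write
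\[
\av f=\E\sum_{u\text{ of depth }\ell}f .
\]
The \emph{context} $\zeta$ of $u$ consists of $\rho$, the position of $u$, and all of
$\omega$ except the configuration at $u$. Given the context, the configuration at $u$ is
a fresh random configuration of height $r-\ell$. So there is a finite measure $\Lambda$
on contexts such that $\av f=\int\E(f\,|\,\zeta)\,d\Lambda(\zeta)$. We drop the
subscript from $s_u$, $P_u$ and $Q_u$. If $f\ge0$ does not depend on $s$, then
\begin{equation}\label{eq_cond}
\av f=J\av{1_{s<0}f}=J\av{1_{0<s<1}f}\le2\av{1_{s>1}f}.
\end{equation}

For a group $a$ at $u$, let $\E_a$ average over all parameters at or below the children
in the group, and put
\[
W_a(s)=\E_a\sum_{c\in\text{group }a}N_c,\qquad W(s)=\sum_aW_a(s).
\]
Only the dependence on $s$ is displayed. These functions are constant for $s\le0$ and
for $s\ge1$. By \eqref{eq_Bessel} at the root, $\av{\tau(W(s))}\le1$. Also
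$\rho\,\tau(PW_u)\le\tau(PB_u)$ by the definition of $P$, so that
$\av{\tau(PW(s))}\le L/\rho_0$. From \eqref{eq_cond} we get
\begin{equation}\label{eq_mass}
\av{\tau(W(0))}\le J,\qquad\av{\tau(W(1))}\le2,\qquad
\av{\tau(PW(1))}\le\frac{2L}{\rho_0}.
\end{equation}

\begin{lemma}\label{l_gronwall}
There are positive operators $Y_a$, not depending on $s$, such that
$\av{\sum_a\tau(Y_a)}\le11JL^2/\sqrt r$ and, for all $s$ and $s'$,
\[
QW_a(s)Q\le\Gamma\big(QW_a(s')Q+Y_a\big).
\]
\end{lemma}
\begin{proof}
Let $c$ be a child of $u$, and let $S_c$ be the sum of the $\Delta_\lambda$ over the
leaves at or below $c$. By \eqref{eq_Delta}, $\pm S_c\le\tilde G_c$. As
${\rm id}-\E_\lambda$ is a selfadjoint projection on scalar functions of $z_\lambda$,
\[
\partial_uW_c=\E_c\big(S_c\,\partial_u\tilde F+\partial_u\tilde F\,S_c\big).
\]
Write $\partial_u\tilde F=D+D'$ as in Lemma~\ref{l_flow}(iii). By \eqref{eq_dom},
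\[
\pm(S_cD+DS_c)\le S_c^2+D^2\le2L\tilde G_c .
\]
Put $C_c=|S_cD'+D'S_c|$ and $H_c=\tilde G_u-\tilde G_c$. Factorising
$S_c=\tilde G_c^{1/2}V\tilde G_c^{1/2}$ and $D'=H_c^{1/2}V'H_c^{1/2}$ with contractions
$V$ and $V'$, we find
\[
\tau(C_c)\le2\,\|\tilde G_c^{1/2}\|_2\,\|\tilde G_c^{1/2}H_c^{1/2}\|_2\,\|H_c^{1/2}\|
\le2\big(L\,\tau(\tilde G_c)\,\tau(\tilde G_cH_c)\big)^{1/2}.
\]
By the Cauchy--Schwarz inequality and Lemma~\ref{l_level},
$\av{\sum_c\tau(C_c)}\le2L^2\sqrt{2/r}$.

We have shown that $\pm\partial_uW_c\le2LB_c+\E_cC_c$. Now $B_c\le\rho W_c+(Z_c)_+$, and
$Q$ does not depend on $s$. Hence
\[
\pm\partial_u(QW_cQ)\le2L\rho\,QW_cQ+Y_c(s),\qquad
Y_c(s)=Q\big(2L(Z_c)_++\E_cC_c\big)Q .
\]
Apply Gr\"onwall's inequality on $[0,1]$ in each vector state, sum over the group, and
apply $\E_a$. This gives the asserted inequality with
$Y_a=\E_a\sum_c\int_0^1Y_c(s)\,ds$. By \eqref{eq_def},
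$\tau(Q(Z_c)_+)\le\varepsilon(Z_c,P)$. So \eqref{eq_cond} and Lemma~\ref{l_level} give
\[
\av{\textstyle\sum_a\tau(Y_a)}\le J\big(8L^2/r+2L^2\sqrt{2/r}\big)\le11JL^2/\sqrt r.
\qedhere
\]
\end{proof}

The projection $Q$ depends on both endpoints of the edge at $u$, so it cannot be used in
a strategy. We replace it by one that depends on only one endpoint. Take $s<0$, and let
$\bar B$ and $\bar W$ be the averages of $\sum_c\tilde G_c$ and $N_u$ over the parameters
strictly below $u$. Let $P^0$ be the spectral projection of $\bar B-\rho\bar W$ for
$(0,\infty)$, and let $Q^0=1-P^0$. By Lemmas~\ref{l_conf}(ii) and~\ref{l_flow}, $Q^0$ is
determined by the context, by $i$, by the skeletons of the children, and by $y$ (if
$i=1$) or $x$ (if $i=2$).

\begin{lemma}\label{l_canonical}
We have $\av{\tau((Q-Q^0)^2\,\bar W)}\le24JL/\sqrt r$.
\end{lemma}
\begin{proof}
Let $Z=\bar B-\rho\bar W$. It is an average of $\sum_cZ_c$ with $s<0$, and
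$A\mapsto\tau(A_+)$ is sublinear. So Lemma~\ref{l_level} and \eqref{eq_cond} give
$\av{\varepsilon(Z,P)}\le4JL/r$.

Let $h=r^{-1/2}$ and $\psi(\rho)=\tau((\bar B-\rho\bar W)_+)$, and put
$\psi_2=\psi(\rho+h)+\psi(\rho-h)-2\psi(\rho)$. The function $\psi$ is convex, with
slopes in $[-\tau(\bar W),0]$. Hence the average of $\psi_2$ over $\rho$ is at most
$h^2\tau(\bar W)$, and $\av{\psi_2}\le h^2J$ by \eqref{eq_mass}.

Let $Z'=Z-h\bar W$, with spectral projection $P'$ for $(0,\infty)$. For any projection
$R$, formula \eqref{eq_def} shows that
\[
\varepsilon(Z,R)=\tau(|Z|(R-P^0)^2),\qquad\varepsilon(Z',R)=\tau(|Z'|(R-P')^2),
\]
and that
\[
\varepsilon(Z',R)\le\varepsilon(Z',R)+\varepsilon(Z+h\bar W,R)=\psi_2+2\varepsilon(Z,R).
\]
Since $h\bar W=Z-Z'\le|Z|+|Z'|$ and $\varepsilon(Z,P^0)=0$, we obtain
\begin{align*}
h\,\tau\big((P-P^0)^2\,\bar W\big)
&\le\varepsilon(Z,P)+2\varepsilon(Z',P)+2\varepsilon(Z',P^0)\\
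&\le5\varepsilon(Z,P)+4\psi_2 .
\end{align*}
The quantity in the statement is therefore at most $(20JL+4J)/\sqrt r$.
\end{proof}

We next define operators that are common to the two values of $i$. Take $s\ge1$. Let
$T'$ be the product of the operators $T_\lambda$ over the leaves of the frozen
configurations at $u$, and let $F^{(a)}$ be $F$ evaluated after flipping $\omega^1_a$ at
$u$. Put
\[
U_a=\half\,TT'(F-F^{(a)}).
\]
By Lemma~\ref{l_conf}(iii), $U_a$ depends neither on $s$ nor on $i$, and for either value
of $i$ the function $F^{(a)}$ is obtained by flipping the children in group $a$. Note
that $\|U_a\|\le1$.

\begin{lemma}\label{l_mass}
We have $\av{\sum_a\|U_a\|_2^2}\ge\mu$.
\end{lemma}
\begin{proof}
By Lemma~\ref{l_gronwall} with $s'=1$, together with \eqref{eq_const}, \eqref{eq_cond}
and \eqref{eq_mass},
\begin{equation}\label{eq_unsat}
\av{1_{s<1}\tau(N_u)}\le\frac L{\rho_0}
+\frac{2\Gamma}J\Big(2+\frac{11JL^2}{\sqrt r}\Big)\le\mu .
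\end{equation}

Consider the leaves of $\omega$, together with the leaves of the frozen configurations at
those nodes of depth $\ell$ for which $s\ge1$. Expand $F$ in a Fourier series in the
parameters of all these leaves, with the other data fixed. Call
$\|\hat F(\mathbf n)\|_2^2$ the weight of the frequency $\mathbf n$. By \eqref{eq_arc},
\eqref{eq_dom} and $\|F-\E_\lambda F\|\le1$, the leaves of $\omega$ satisfy
$\E\sum_\lambda\|F-\E_\lambda F\|_2^2\le L/2$. The additional leaves satisfy the same
bound, because changing $i$ at a node with $s\ge1$ preserves both the measure and $F$.
Therefore
\[
\E\sum_{\mathbf n}|{\rm supp}\,\mathbf n|\,\|\hat F(\mathbf n)\|_2^2\le L,
\]
and the frequencies with $|{\rm supp}\,\mathbf n|>k$ have expected total weight at most
$1/16K$.

Call $\mathbf n$ odd if the sum of its entries over the leaves of $\omega$ is odd. By
\eqref{eq_odd} and Lemma~\ref{l_conf}(i), the odd frequencies have total weight at least
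$1/8K$. So those with $|{\rm supp}\,\mathbf n|\le k$ have expected total weight at least
$1/16K$. For each of them there are a node $u$ of depth $\ell$ and a group $a$ at $u$
over whose leaves $\mathbf n$ has odd sum. By Parseval's identity, the frequency
contributes at least $4^{-k}$ times its weight to the mean of $\tau(N_u)$ if $s_u<1$, and
to the mean of $\|U_a\|_2^2$ if $s_u\ge1$. Thus
\[
2\mu=\frac{4^{-k}}{16K}\le\av{1_{s<1}\tau(N_u)}+\av{\textstyle\sum_a\|U_a\|_2^2},
\]
and the lemma follows from \eqref{eq_unsat}.
\end{proof}

Let $H_a=Q^0W_a(0)Q^0$, and let $R_a$ be its spectral projection for $(\kappa,\infty)$.
We write $R^1_a$ and $R^2_a$ for the projections obtained by setting $i=1$ and $i=2$ at
$u$, with all the other data unchanged.

\begin{lemma}\label{l_lists}
For $j=1,2$ we have $\av{\sum_a\|(1-R^j_a)U_a\|_2^2}\le\mu/16$.
\end{lemma}
\begin{proof}
We first show that
\begin{equation}\label{eq_light}
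\av{\textstyle\sum_a\tau((1-R_a)H_a)}\le\frac{6J^2rL}{\log(e/\kappa)} .
\end{equation}
Take $s<0$. Let $T_a$ be the product of the $T_\lambda$ over the leaves of $\omega$ that
are not at or below group $a$. Let $f$ be $T_aF$ minus its average over the parameters of
the remaining leaves, and let $V=\E_af^2$. Parseval's identity and $j4^{-j}\le1$ give
$W_a(0)\le V$. Comparing generalised singular numbers \cite{fako}, we have
\[
\tau((1-R_a)H_a)\le\tau(\min\{H_a,\kappa\})\le\tau(\min\{V,\kappa\}).
\]
Let $w$ range over the nodes at or below group $a$. By \eqref{eq_arc}, \eqref{eq_dom} and
Lemma~\ref{l_flow}(ii),
\[
\E_a\|f\|_1\le\sum_w\E_a\tau(T_aG_w),\qquad
\E_a\|\partial_wf\|_1\le2\,\E_a\tau(T_aG_w).
\]
Lemma~\ref{l_entropy} therefore gives
$\log(e/\kappa)\,\tau(\min\{V,\kappa\})\le6J\sum_w\E_a\tau(T_aG_w)$. The averages $\E_a$
and $T_a$ preserve expectations, and the sum of $\tau(G_w)$ over the nodes of any one
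depth is at most $L$. Summing over at most $r$ depths and using \eqref{eq_cond}, we obtain
\eqref{eq_light}.

The projection $R_a$ depends neither on the frozen configurations at $u$ nor on the
parameters at or below group $a$. Multiplication by $1-R_a$ thus commutes with $T'$ and
with the Fourier expansion in the leaves of the group. Now $U_a$ is obtained from
$\tilde F$, with $s=1$, by keeping the frequencies that have odd sum over those leaves and
then applying the contraction $T'$. Each such frequency occurs in at least one of the
corresponding $\Delta_\lambda$. Hence
\[
\av{\textstyle\sum_a\|(1-R_a)U_a\|_2^2}\le\av{\textstyle\sum_a\tau((1-R_a)W_a(1))}.
\]
We use the inequality $\|A+B\|_2^2\le2\|A\|_2^2+2\|B\|_2^2$ twice, and
Lemma~\ref{l_gronwall} once:
\begin{align*}
\tau((1-R_a)W_a(1))&\le2\tau(PW_a(1))+2\tau((1-R_a)QW_a(1)Q),\\
\tau((1-R_a)QW_a(1)Q)&\le\Gamma\,\tau((1-R_a)QW_a(0)Q)+\Gamma\,\tau(Y_a),\\
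\tau((1-R_a)QW_a(0)Q)&\le2\tau((1-R_a)H_a)+2\tau((Q-Q^0)^2W_a(0)).
\end{align*}
Note that $\bar W$ is an average of $W(0)$ over parameters on which $Q$ and $Q^0$ do not
depend. Conditioning on $i=j$ costs a factor of at most $2$. By \eqref{eq_mass},
\eqref{eq_light} and Lemmas~\ref{l_gronwall} and~\ref{l_canonical}, the quantity in the
statement is at most
\[
\frac{8L}{\rho_0}+4\Gamma\Big(\frac{12J^2rL}{\log(e/\kappa)}+\frac{48JL}{\sqrt r}
+\frac{11JL^2}{\sqrt r}\Big).
\]
Since $L\ge16$, this is at most $3\cdot\mu/48$ by the choice of $\rho_0$ and
\eqref{eq_const}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th_sound}]
Write
\[
R^1_aR^2_aU_a=U_a-(1-R^1_a)U_a-R^1_a(1-R^2_a)U_a .
\]
By the triangle inequality and Lemmas~\ref{l_mass} and~\ref{l_lists},
$\av{\sum_a\|R^1_aR^2_aU_a\|_2^2}\ge\mu/4$. Since $\|U_a\|\le1$, it follows that
\begin{equation}\label{eq_overlap}
\av{\textstyle\sum_a\tau(R^1_aR^2_a)}\ge\mu/4 .
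\end{equation}

For each context $\zeta$, define
\begin{align*}
M_{y,a}&=\E\big(Q^0N_aQ^0\,\big|\,\zeta,\ e,\ i=1,\ s<0\big),&&a\in A_y,\\
M_{x,b}&=\E\big(Q^0N_bQ^0\,\big|\,\zeta,\ e,\ i=2,\ s<0\big),&&b\in A_x,
\end{align*}
where $N_a$ and $N_b$ belong to the children $a$ and $b$ of $u$. By
Lemma~\ref{l_conf}(ii) and the description of $Q^0$, the first depends on $e$ only through
$y$, and the second only through $x$. Since $Q^0$ does not depend on the parameters below
$u$, \eqref{eq_Bessel} summed over the children gives $\sum_aM_{y,a}\le1$ and
$\sum_bM_{x,b}\le1$; here we use that the proof of \eqref{eq_Bessel} averages only over
leaf parameters, and so applies with $s$ fixed.

As $R_a\le\kappa^{-1}H_a$, we have
\[
\E(R^1_a\,|\,\zeta,e)\le\kappa^{-1}M_{y,a},\qquad
\E(R^2_a\,|\,\zeta,e)\le\kappa^{-1}\sum_{\pi_e(b)=a}M_{x,b}.
\]
Given $\zeta$ and $e$, the projection $R^1_a$ is a function of the configurations
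$\omega^1_c$ at $u$, and $R^2_a$ is a function of the $\omega^2_c$. They are therefore
independent, and \eqref{eq_overlap} yields
\[
\int\E_e\sum_b\tau(M_{x,b}M_{y,\pi_e(b)})\,d\Lambda\ge\frac{\kappa^2\mu}4 .
\]
On the other hand, by \eqref{eq_mass},
\[
\int\E_e\Big(\sum_b\tau(M_{x,b})+\sum_a\tau(M_{y,a})\Big)d\Lambda
=2\av{\tau(Q^0\bar W)}\le2J .
\]
Hence, for some context, the operators are not all zero and satisfy \eqref{eq_weak} with
$\gamma=\kappa^2\mu/8J$. They lie in the $\rt$-algebra $\cl M$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th_main}]
Compute $r$ and $\gamma$ from Theorem~\ref{th_sound}, and then $\cl P$ from
Proposition~\ref{p_rep}. If $G(\cl P,m,r)$ has a loop, then $\cl G$ has no perfect
strategy in any model, by Propositions~\ref{p_rep}(i) and~\ref{p_complete}; in this case
let $G$ be the complete graph on $K$ vertices. Otherwise let $G=G(\cl P,m,r)$. Part (i)
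follows from the same two propositions, since $\chi(C_{2m+1})=3$ and
$\chi_{\rf}(C_{2m+1})=2+\frac1m$. If $\xi_{\rt}(G)<K$, then \eqref{eq_rep} holds in some
$\rt$-algebra, so $\delta_{\rt}(\cl G)<\epsilon$ by Theorem~\ref{th_sound} and
Proposition~\ref{p_rep}(ii). This proves (ii).
\end{proof}

\section{Undecidability and unbounded gaps}\label{s_cons}

We now apply Theorem~\ref{th_main} to specific games. We use the following two theorems,
in their form for synchronous games.

\begin{theorem}[\cite{mipre}, \cite{lin}]\label{th_mip}
From a Turing machine $\mathsf M$ one can compute synchronous games $\cl G_{\mathsf M}$
and $\cl G'_{\mathsf M}$ such that:
\begin{itemize}
\item[(i)] if $\mathsf M$ halts, then $\cl G_{\mathsf M}$ has a perfect $\rqq$-strategy,
and otherwise $\delta_{\rqa}(\cl G_{\mathsf M})\ge\half$;
\item[(ii)] if $\mathsf M$ does not halt, then $\cl G'_{\mathsf M}$ has a perfect
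$\rqc$-strategy, and otherwise $\delta_{\rqc}(\cl G'_{\mathsf M})\ge\half$.
\end{itemize}
\end{theorem}

Hardness below refers to computable reductions. Recall that the relation $G\to_{\rqq}H$
is recursively enumerable, by a search over dimensions and Tarski's theorem, and that the
failure of $G\to_{\rqc}H$ is recursively enumerable, by the hierarchy of \cite{npa}.

\begin{cor}\label{c_hard}
Let $m\ge1$ and $K>3$.
\begin{itemize}
\item[(i)] It is RE-hard to distinguish $G\to_{\rqq}C_{2m+1}$ from $\xi_{\rqa}(G)\ge K$.
\item[(ii)] It is coRE-hard to distinguish $G\to_{\rqc}C_{2m+1}$ from
$\xi_{\rtr}(G)\ge K$.
\end{itemize}
Consequently, if $\beta$ is one of $\chi_{\rqq}$, $\chi_{\rqa}$, $\chi_{\rqc}$,
$\xi_{\rf}$, $\xi_{\rtr}$, and $f$ is any non-decreasing function, then there is no
computable integer-valued graph parameter $a$ with $\beta(G)\le a(G)\le f(\beta(G))$ for
all $G$.
\end{cor}
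\begin{proof}
Parts (i) and (ii) are immediate from Theorems~\ref{th_main} and~\ref{th_mip}. For the
last assertion, take $K>f(3)$.
\end{proof}

\begin{cor}\label{c_hn}
Let $H$ be a non-bipartite graph.
\begin{itemize}
\item[(i)] Deciding whether $G\to_{\rqq}H$ is RE-complete, and deciding whether
$G\to_{\rqc}H$ is coRE-complete.
\item[(ii)] If $H\to H'$ and $\rt\in\{\rqq,\rqa,\rqc\}$, then no algorithm distinguishes
$G\to_{\rt}H$ from $G\not\to_{\rt}H'$.
\end{itemize}
\end{cor}
\begin{proof}
Choose $m$ with $C_{2m+1}\to H$, and $K>|V(H')|$, where $H'=H$ in (i). If
$G\to_{\rt}H'$ then $\xi_{\rt}(G)\le|V(H')|$. Now apply Corollary~\ref{c_hard}.
\end{proof}

Odd cycles have tracial rank greater than $2$ \cite[Theorem~7.4]{psstw}. So if $H$ is
bipartite and has an edge, then $G\to_{\rt}H$ holds exactly when $G$ is bipartite. Thus
Corollary~\ref{c_hn} gives a complete dichotomy, and the numbers $3$ and $2+\frac1m$ in
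Theorem~\ref{th_main} cannot be replaced by $2$.

\begin{cor}\label{c_gaps}
For all $m\ge1$ and $K>3$ there are graphs $G_1$ and $G_2$ with
\[
\chi_{\rqc}(G_1)=3,\quad\xi_{\rtr}(G_1)\le2+\tfrac1m,\quad\xi_{\rqa}(G_1)\ge K,
\]
\[
\chi_{\rqq}(G_2)=3,\quad\xi_{\rf}(G_2)\le2+\tfrac1m,\quad\chi_{\rf}(G_2)\ge K .
\]
In particular, $\chi_{\rqq}(G_1)$, $\chi_{\rqa}(G_1)$ and $\xi_{\rf}(G_1)$ are all at
least $K$.
\end{cor}
\begin{proof}
Let $G_{\mathsf M}$ be the graph obtained from $\cl G_{\mathsf M}$ with $\epsilon=\half$.
The machines with $G_{\mathsf M}\not\to_{\rqc}C_{2m+1}$ form a recursively enumerable set,
and none of them halts. So some machine that does not halt lies outside this set, and we
let $G_1$ be its graph. For $G_2$, start from the $c$-colouring game of a graph $H$ with
$\chi_{\rqq}(H)=c<\chi(H)$, as in \cite{cmnsw}. It has a perfect $\rqq$-strategy, and its
local defect is positive by compactness. Neither $G_1$ nor $G_2$ is bipartite, which gives
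the two equalities.
\end{proof}

Our last corollary concerns the hierarchy of \cite{psstw}. That the level $N_n$ has no
computable bound already follows from \cite{harris,slofstra}. In fact computable levels
give no approximation at all.

\begin{cor}
For every computable function $N:\bb N\to\bb N$ and every $K$, there is a graph $G$ such
that
\[
\chi_{\rqc}^{N(|V(G)|)}(G)\le3\qquad\text{and}\qquad\chi_{\rqc}(G)\ge\xi_{\rtr}(G)\ge K .
\]
\end{cor}
\begin{proof}
We may assume that $K>3$. The first inequality expresses the feasibility of one of finitely
many explicit semidefinite programs, so it is decidable by Tarski's theorem. It holds
whenever $\chi_{\rqc}(G)\le3$ \cite[Theorem~3.10]{psstw}. If it failed for every graph with
$\xi_{\rtr}(G)\ge K$, it would solve the problem in Corollary~\ref{c_hard}(ii).
\end{proof}

\begin{remark}\label{r_open}
Corollary~\ref{c_gaps} shows that the first and the third of the inequalities
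\[
\chi_{\rqc}\le\chi_{\rqa}\le\chi_{\rqq}\le\chi
\]
cannot be reversed up to any function. We have not been able to decide this for the second.
Our lower bound produces correlations of small defect, and
$\delta_{\rqq}=\delta_{\rqa}$, so it does not distinguish these two models. One would need
a version of Theorem~\ref{th_main} in which $\chi_{\rqq}(G)<K$ yields a perfect
$\rqq$-strategy. We also make no claim about the running time of the construction.
\end{remark}

\end{document}
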